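\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sW}{\mathsf{W}}

\title{On the Extinction of the Contact Process\\ at its Lower Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
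We prove that the critical contact process dies out on every infinite connected
transitive graph of finite degree. Nothing is assumed about growth, amenability or
unimodularity. The infection rates may be given by any summable invariant kernel,
symmetric or not, whose support connects the graph. This complements the identity
$\lambda_T=\lambda_H$ of Aizenman and Jung by deciding what happens at the transition
point itself. The statement was known on $\Z^d$, under conditions on the decay of the
rates, and on regular trees and nonamenable groups. We also show that the survival
probability is continuous in the rates, and that both it and the critical point are
continuous under local convergence of the graph. The proof compares the contact
process with a branching process in which nearby individuals share their offspring.
That process is shown to survive by a renormalization which doubles its mean
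offspring number.
\end{abstract}

\noindent{\small{\em AMS subject classification:} 60K35.
{\em Keywords:} contact process, critical behavior, transitive graph, locality,
long-range interaction, oriented percolation.}

\tableofcontents

\section{Introduction and statement of the main results}

In the contact process of Harris~\cite{H}, infected sites heal at rate $1$ and infect
other sites at rates proportional to a parameter $\lambda$. Two thresholds mark the end
of the small-$\lambda$ phase: $\lambda_T$, at which the expected total infected time
diverges, and $\lambda_H$, beyond which the infection can last forever. Aizenman and
Jung~\cite{AJ} proved that $\lambda_T=\lambda_H$ on all transitive graphs, following
work of Aizenman and Barsky~\cite{AB}, Menshikov~\cite{M}, and Bezuidenhout and
Grimmett~\cite{BG91}. Their theorem decides between survival and extinction at every
value of $\lambda$ but one, and they point out the remaining case in
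\cite[Section~5, Remark~4]{AJ}. Here we show that on every infinite transitive graph:
\begin{enumerate}
\item The infection dies out at the transition point.
\item The survival probability is continuous in the infection rates. In particular,
a surviving process still survives when all sufficiently long transmissions are
suppressed.
\item The survival probability and the transition point are determined, to any given
accuracy, by a large finite ball of the graph.
\end{enumerate}

The first statement is due to Bezuidenhout and Grimmett~\cite{BG90} for the
nearest-neighbor process on $\Z^d$, and to Bezuidenhout and Gray~\cite{BGray} for
finite-range rates there. Bethuelsen and Namugera~\cite{BN} recently obtained the first
two statements on $\Z^d$ for rates which are $O(|x-y|^{-\alpha})$ with $\alpha>2d+1$,
and for rates which have the lattice symmetries and are comparable to $|x-y|^{-\alpha}$
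with $\alpha>d$. They also raise the question of locality. These works use block
constructions tied to the geometry of $\Z^d$. Extinction at criticality was proved by
other means on regular trees by Morrow, Schinazi and Zhang~\cite{MSZ}, and on
nonamenable groups, under an irreducibility condition, by Swart~\cite{Sw}. For general
groups it is recorded as open by Campailla and Swart~\cite{CS}.

For unoriented bond percolation, the analog of the first statement is the subject of the
recent preprint~\cite{O}, and locality of the critical point was proved by Easo and
Hutchcroft~\cite{EH}. We do not use these results. Our argument rests on the Markov
property in time, and needs no structure theory of groups.

\subsection{The model and its parameters}

Let $\G=(V,E)$ be an infinite, connected, locally finite graph with a root $o$, and let
$\Gamma$ be a group of automorphisms which acts transitively on $V$. A {\em kernel} is
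a function $w:V\times V\to[0,\infty)$ with $w(\gamma x,\gamma y)=w(x,y)$ for all
$\gamma\in\Gamma$. Its {\em mass} is $|w|=\sum_y w(o,y)$. It has {\em finite range} if
$w(o,\cdot)$ has finite support.

Let $J$ be a kernel with $|J|<\infty$ and $J(o,o)=0$. In the contact process with rates
$J$, an infected site $x$ heals at rate $1$ and infects $y$ at rate $J(x,y)$. We use the
graphical representation by independent Poisson processes of healing marks and
infection arrows. The infected set at time $t$, starting from a finite set $X$, is
denoted $A_t^X$, and $A_t=A_t^{\{o\}}$. Put
\begin{equation}
\theta(J)=\PP(A_t\ne\emptyset\text{ for all }t),\qquad
\lambda_c=\sup\{\lambda:\theta(\lambda J)=0\}.
\end{equation}
Comparison with a branching process gives $\lambda_c\ge 1/|J|$. For symmetric $J$,
$\theta$ is also the density of the upper invariant measure, $\lambda_c=\lambda_H$, and
the main theorem of~\cite{AJ} states that for the process with rates $\lambda J$
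\begin{equation}\label{AJ}
\int_0^\infty \EE|A_t|\,dt<\infty\qquad\text{whenever }\lambda<\lambda_c .
\end{equation}
In the {\em nearest-neighbor} process $J$ is the adjacency matrix of $\G$. We then
write $\theta_\G(\lambda)$ and $\lambda_c(\G)$.

\begin{definition}
$J$ is {\em non-degenerate} if, for some $\kappa>0$, the undirected graph formed by the
pairs $(x,y)$ with $J(x,y)\ge\kappa$ has infinite components.
\end{definition}

This holds whenever the undirected graph formed by the pairs with $J(x,y)>0$ is
connected. Indeed, finitely many such pairs suffice to join $o$ to its neighbors in
$\G$. It also holds for every non-zero translation-invariant kernel on $\Z^d$.

\subsection{Summary of the main results}

\begin{theorem}\label{thm:main}
For any non-degenerate kernel $J$ of finite mass on an infinite transitive graph, the
function $\lambda\mapsto\theta(\lambda J)$ is continuous on $[0,\infty)$, and
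\begin{equation}
\theta(\lambda_c J)=0 .
\end{equation}
\end{theorem}

Together with \eqref{AJ}, this says for symmetric $J$ that the infection survives if
and only if $\lambda>\lambda_T$, and that the upper invariant measure is trivial at the
transition point.

Theorem~\ref{thm:main} follows from a stronger continuity statement. We say that
$\G_n\to\G$ {\em locally} if, for each $r$, the rooted balls of radius $r$ in $\G_n$
and in $\G$ are isomorphic for all large $n$.

\begin{theorem}\label{thm:cont}
{\rm(i)} Let $J$ be non-degenerate and of finite mass, and let $J_n$ be kernels with
$\sum_y|J_n(o,y)-J(o,y)|\to0$. Then $\theta(J_n)\to\theta(J)$.

{\rm(ii)} Let $\G_n$ and $\G$ be infinite, connected, locally finite transitive graphs
with $\G_n\to\G$ locally, and let $\lambda_n\to\lambda$. Then
\begin{equation}
\theta_{\G_n}(\lambda_n)\to\theta_\G(\lambda)\qquad\text{and}\qquad
\lambda_c(\G_n)\to\lambda_c(\G).
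\end{equation}
\end{theorem}

Part (i) applies in particular to the finite-range truncations of $J$. On $\Z^d$ it
removes all the tail conditions of~\cite{BN}. Non-degeneracy cannot be dropped from
it; see Section~\ref{sec:remarks}. The bound \eqref{AJ} is used only for the
convergence of $\lambda_c(\G_n)$.

\subsection{The key comparison}

Families of sets $S(x)\subset V$, $x\in V$, are always taken to be invariant, that is,
$S(\gamma x)=\gamma S(x)$. We write $S(X)=\bigcup_{x\in X}S(x)$. As in~\cite{BG90}, a
fully infected finite set $S(x)$ serves as a seed. Different seeds interfere with one
another, and the first step is to bound this interference without any geometry.

\begin{proposition}\label{prop:comp}
Let $S$ be a family of finite sets, and let $T,p,M>0$ satisfy
\begin{equation}\label{crit}
\EE\, e^{-p|A_T^{S(o)}|}<e^{-M}.
\end{equation}
Then there is a finite-range kernel $w$ of mass $M$ such that, for all finite
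$X\subset V$ and all $F\subset V$,
\begin{equation}\label{comp}
\EE\, e^{-p|A_T^{S(X)}\cap F|}\ \le\ \exp\Big(-\sum_{z\in F}\max_{x\in X}w(x,z)\Big).
\end{equation}
Moreover, $w(x,z)>0$ only if $\PP(z\in A_T^{S(x)})>0$.
\end{proposition}

The right side of \eqref{comp} is the probability that a certain Poisson process misses
$F$. A branching random walk would have a sum over $x$ in place of the maximum. This
leads to the following model.

A {\em neighborhood system} is a family $N$ of finite sets with $x\in N(x)$, such that
the undirected graph joining each $x$ to the other points of $N(x)$ has infinite
components. Put $D=|N(x)|\ge2$. The {\em shared branching process} with kernel $w$ is
the following Markov chain on finite sets. Given the current state $X$, select each
$z\in V$ independently with probability
$1-\exp(-\max_{x\in X}w(x,z))$. The next state is $N(Z)$, where $Z$ is the selected set.

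Let $\Gamma_x$ be the stabilizer of $x$, and call a pair $(x,y)$ {\em balanced} if
$|\Gamma_x y|=|\Gamma_y x|$. On a Cayley graph, with $\Gamma$ the underlying group, all
pairs are balanced.

\begin{theorem}\label{thm:shared}
For each $D$ there is a number $M_0(D)$, depending on nothing else, with the following
property. Let $N$ be a neighborhood system with $|N(x)|=D$, and let $w$ be a
finite-range kernel of mass $M\ge M_0(D)$. Suppose that either
\begin{enumerate}
\item[{\rm(a)}] all pairs $(x,y)$ with $y\in N(x)$ or $w(x,y)>0$ are balanced, or
\item[{\rm(b)}] some pair $(x,y)$ with $y\in N(x)$ is not balanced.
\end{enumerate}
Then the shared branching process started from $\{o\}$ dies out with probability at
most $\exp(-M^{1/4})$.
\end{theorem}

The point is that $M_0$ does not depend on the range or the shape of $w$, over which
Proposition~\ref{prop:comp} gives no control. This turns \eqref{crit} into a
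finite-size criterion for survival.

Proposition~\ref{prop:comp} is proved in Section~\ref{sec:comp},
Theorem~\ref{thm:shared} in Section~\ref{sec:shared}, and the main results in
Section~\ref{sec:analysis}. We begin with two general tools.

\section{Two correlation inequalities}

Consider a countable directed graph whose edges are open independently, with arbitrary
probabilities. Let $k(X,Y)$ be the probability that no open directed path leads from
$X$ to $Y$. Paths of length zero are allowed. The next lemma is a two-sided form of the
inequalities of van den Berg and Kahn~\cite{BK} and van den Berg, H\"aggstr\"om and
Kahn~\cite{BHK}. The induction which proves it is theirs.

\begin{lemma}\label{lem:four}
For all sets of vertices $X,X',Y,Y'$,
\begin{equation}\label{four}
k(X,Y)\,k(X',Y')\ \le\ k(X\cup X',Y\cap Y')\,k(X\cap X',Y\cup Y').
\end{equation}
\end{lemma}

\begin{proof}
By exhaustion we may assume that the graph is finite. We induct on the number of edges.

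Suppose that some edge $(a,b)$ has $b\in Y\cap Y'$. Let $\omega\in\{0,1\}$ be its
state, put $Z_0=\emptyset$ and $Z_1=\{a\}$, and let $k^-$ refer to the graph without
this edge. Whenever $b\in Y''$ we have $k(X'',Y'')=\EE\,k^-(X'',Y''\cup Z_\omega)$, and
this applies to all four terms of \eqref{four}. By the induction hypothesis and
monotonicity, for $\omega,\omega'\in\{0,1\}$,
\begin{multline*}
k^-(X,Y\cup Z_\omega)\,k^-(X',Y'\cup Z_{\omega'})\\
\le k^-\big(X\cup X',(Y\cap Y')\cup Z_{\omega\wedge\omega'}\big)\,
k^-\big(X\cap X',Y\cup Y'\cup Z_{\omega\vee\omega'}\big).
\end{multline*}
The four functions theorem~\cite{AD} says that, under a product measure,
$f_1(\omega)f_2(\omega')\le f_3(\omega\wedge\omega')f_4(\omega\vee\omega')$ for
non-negative $f_i$ implies $\EE f_1\,\EE f_2\le\EE f_3\,\EE f_4$. This gives
\eqref{four}. If some edge starts in $X\cap X'$, apply the same argument with all edges
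reversed.

In the remaining case no edge enters $Y\cap Y'$ and none leaves $X\cap X'$. Each factor
on the right of \eqref{four} is then $1$, unless its two arguments intersect. If they
do, then $X\cap Y$ or $X'\cap Y'$ is non-empty, and the left side vanishes.
\end{proof}

The second tool is a variant of Janson's inequality~\cite{J}. An {\em intensity} is a
finitely supported function $f:V\to[0,\infty)$. We write $f(F)=\sum_{x\in F}f(x)$ and
$|f|=f(V)$. For a function $\Phi$ of finite point configurations, counted with
multiplicity, put $\partial_x\Phi(\Pi)=\Phi(\Pi+\delta_x)-\Phi(\Pi)$.

\begin{lemma}\label{lem:tail}
Let $\Pi$ be a Poisson process with intensity $f$. Suppose that $\Phi\ge0$, and that
each $\partial_x\Phi$ is non-negative and non-increasing. Then
\begin{equation}
\EE\,e^{-\Phi(\Pi)}\le
\exp\Big(-\sum_x f(x)\,\EE\big[1-e^{-\partial_x\Phi(\Pi)}\big]\Big).
\end{equation}
\end{lemma}

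\begin{proof}
Let $\Pi_t$ have intensity $tf$, and put $Z(t)=\EE e^{-\Phi(\Pi_t)}$. Differentiating
the Poisson weights gives
\[
-Z'(t)=\sum_x f(x)\,\EE\big[e^{-\Phi(\Pi_t)}\big(1-e^{-\partial_x\Phi(\Pi_t)}\big)\big].
\]
Both factors in the expectation are non-increasing in $\Pi_t$. By Harris' inequality
and monotonicity in $t$, the expectation is at least
$Z(t)\,\EE[1-e^{-\partial_x\Phi(\Pi_1)}]$ for $t\le1$. Integrate, using $Z(0)\le1$.
\end{proof}

\section{Derivation of the comparison}\label{sec:comp}

\subsection{A dictionary of random maps}

For an intensity $f$, let $\Poi(f)$ be the set of sites occupied by a Poisson process
with intensity $f$. It misses $F$ with probability $e^{-f(F)}$. For random finite sets
we write
\begin{equation}
\xi\succeq\eta\qquad\text{if}\qquad
\PP(\xi\cap F=\emptyset)\le\PP(\eta\cap F=\emptyset)\quad\text{for all }F\subset V .
\end{equation}
This order is weaker than stochastic domination, and the difference is essential in
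Section~\ref{sec:shared}.

A random map $\sU$ from finite sets to finite sets is {\em additive} if
$\sU X=\bigcup_{x\in X}\sU x$, where $\sU x=\sU\{x\}$. In a product of such maps, the
factors are taken independent of each other and of the set on which they act. Since
$\sU\xi$ misses $F$ exactly when $\xi$ misses $\{x:\sU x\cap F\neq\emptyset\}$,
\begin{equation}\label{mono}
\xi\succeq\eta\quad\Longrightarrow\quad\sU\xi\succeq\sU\eta .
\end{equation}
By conditioning, a relation $\sU X\succeq\sU'X$ for all deterministic $X$ extends to
random $X$. These two facts will be used without comment. By induction they give, for
additive $\sU,\sU',\sB$ and integers $t\ge0$,
\begin{equation}\label{iter}
\sU\sB X\succeq\sB\sU'X\ \text{ for all }X\quad\Longrightarrow\quad
\sU^t\sB\xi\succeq\sB(\sU')^t\xi .
\end{equation}

We need the following additive maps, whose laws are all $\Gamma$-invariant.
\begin{itemize}
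\item The contact process $\sC_tX=A_t^X$, and the deterministic maps $\sN X=N(X)$ and
$\sS X=S(X)$.
\item Independent thinning $\sI_p$, with $\sI_pX$ distributed as $\Poi(p1_X)$.
\item {\em Private} offspring $\sB_w$. The sets $\sB_wx$ are independent, with laws
$\Poi(w(x,\cdot))$.
\item {\em Shared} offspring $\sW_wX=\{z:\tau_z\le\max_{x\in X}w(x,z)\}$, where the
$\tau_z$ are independent standard exponential variables. Thus $\sW_wX$ is distributed
as $\Poi(\max_{x\in X}w(x,\cdot))$.
\end{itemize}
Here $w$ has finite range. One step of the shared branching process is
$\sT_w=\sN\sW_w$.

Call $\sU$ a {\em percolation map} if it can be realized in a countable directed graph
with independent edges, containing an input copy and an output copy of $V$, so that
$\sU X$ is the set of outputs reached from the inputs $X$. Products of percolation maps
are percolation maps. The maps $\sN,\sS,\sI_p,\sB_w$ are clearly of this kind. So is
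$\sW_w$. To see this, let $0=t_0<t_1<\dots<t_m$ be $0$ and the values of $w$, and
introduce vertices $(z,i)$ for $1\le i\le m$. Join the input $x$ to $(z,i)$ by an open
edge if $w(x,z)\ge t_i$. Join $(z,i)$ to the output $z$ by an edge which is open with
probability $1-e^{-(t_i-t_{i-1})}$.

\subsection{Domination of shared offspring}

That conditional correlation inequalities yield product-measure lower bounds for the
contact process was shown by Liggett and Steif~\cite{LS}. What we need is one such
bound which holds for all initial sets at once.

\begin{lemma}\label{lem:comp}
Let $\sU$ be an invariant percolation map, or a map $\sC_T\sS$. Suppose that
$\EE e^{-p|\sU o|}<e^{-M}$, where $p,M>0$. Then there is a finite-range kernel $w$ of
mass $M$ such that
\[
\sI_p\sU X\succeq\sW_wX\qquad\text{for all finite }X,
\]
and $w(x,z)>0$ only if $\PP(z\in\sU x)>0$.
\end{lemma}

\begin{proof}
For $s>0$ define
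\[
\kappa_s(x,z)=\frac{\EE\big[1_{\{z\in\sU x\}}\,e^{-s|\sU x|}\big]}{\EE\,e^{-s|\sU x|}} .
\]
We claim that for $x\in X$, $z\in V$ and $F\subset V$,
\begin{equation}\label{marg}
\frac{\EE\big[1_{\{z\in\sU X\}}\,e^{-s|\sU X\cap F|}\big]}{\EE\,e^{-s|\sU X\cap F|}}
\ \ge\ \kappa_s(x,z).
\end{equation}
Let $\sU$ be a percolation map. Attach to each output $y$ a new vertex $y^*$, by an edge
$(y,y^*)$ which is open with probability $1-e^{-s}$. Then
$k(X,F^*)=\EE e^{-s|\sU X\cap F|}$. Lemma~\ref{lem:four}, applied to the pairs
$(X,F^*\cup\{z\})$ and $(\{x\},V^*)$, gives
\[
\frac{k(X,F^*\cup\{z\})}{k(X,F^*)}\ \le\ \frac{k(\{x\},V^*\cup\{z\})}{k(\{x\},V^*)} .
\]
Subtracting both sides from $1$ yields \eqref{marg}. For $\sU=\sC_T\sS$, inequality
\eqref{marg} follows by the discretization in Appendix~\ref{app:disc}.

The sum over $z\in F$ of the left side of \eqref{marg} is the $s$-derivative of
$-\log\EE e^{-s|\sU X\cap F|}$. Put $\bar w(x,z)=\int_0^p\kappa_s(x,z)\,ds$.
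Integration over $s\in(0,p]$ gives
\[
-\log\EE e^{-p|\sU X\cap F|}\ \ge\ \sum_{z\in F}\int_0^p\max_{x\in X}\kappa_s(x,z)\,ds
\ \ge\ \sum_{z\in F}\max_{x\in X}\bar w(x,z).
\]
The same differentiation shows that $|\bar w|=-\log\EE e^{-p|\sU o|}$, which is finite
and exceeds $M$. Delete the entries of $\bar w$ which lie below a sufficiently small
positive number, and scale the result down to mass $M$. This produces $w$.
\end{proof}

Proposition~\ref{prop:comp} is the case $\sU=\sC_T\sS$.

\section{Survival of the shared branching process}\label{sec:shared}

Until Section~\ref{sec:endshared} the graph $\G$ plays no role. We use only that
$\Gamma$ acts transitively on the countable set $V$, and we assume the
{\em mass-transport identity}
\begin{equation}\label{mtp}
\sum_y \phi(o,y)=\sum_y \phi(y,o)\qquad\text{for every kernel }\phi .
\end{equation}
In particular every kernel of mass $1$ is doubly stochastic. Fix a neighborhood system
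$N$, and put $\rho(x,y)=D^{-1}1_{\{y\in N(x)\}}$. Kernels are multiplied as matrices,
and intensities are row vectors. Since $\rho(x,F)\le1_{\{N(x)\cap F\ne\emptyset\}}$,
\begin{equation}\label{shift}
\sN\Poi(f)\succeq\Poi(f\rho).
\end{equation}

\noindent{\bf Remark:} Here is an outline of the argument. A sparse Poisson set is
carried along by the process like the distribution of a random walk, with a tiny loss
per step. Once it has spread out, its points have separate offspring, so the population
can be multiplied by a large power of $M$. In the order $\succeq$, a Poisson set may be
regrouped into families of $9M$ points at the cost of a factor of order $M$ in their
number, and the growth more than pays for this. A family is much less likely to die out
than an individual. By Lemma~\ref{lem:comp}, the families therefore dominate a shared
branching process of mass $2M$.

\subsection{Spreading of random walks}

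The next lemma is the only place where the infinite components of $N$ are used. Its
proof packs balls along a path, in the spirit of the growth and isoperimetric estimates
for groups in~\cite{Ol,CSC}.

\begin{lemma}\label{lem:spread}
Let $\mu$ be a finite-range kernel of mass $1$ whose entries are at most $1/b$, and let
$P=\mu\rho$. Then for all $n\ge1$ and $x,z\in V$,
\begin{equation}
P^{2n}(x,z)\le\frac{64D}{b\sqrt n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi_y=P^n(y,\cdot)\in\ell^2(V)$ and $e_n=\|\varphi_o\|^2$. By double
stochasticity all entries of $P^n$ are at most $1/b$, so $e_n\le1/b$. The function
$d(x,y)=\|\varphi_x-\varphi_y\|$ is an invariant pseudo-metric. If $Y$ has law
$P(o,\cdot)$, then $P^{n+1}(o,\cdot)=\EE\varphi_Y$. Hence
\[
\sigma^2:=e_n-e_{n+1}=\EE\|\varphi_Y-\EE\varphi_Y\|^2 .
\]
Put $s=2D\sigma$. We record three facts about $d$.

{\em (1) Every closed ball of radius $s$ has at least $b/2$ points.} With probability
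at least $1/2$ we have $\|\varphi_Y-\EE\varphi_Y\|\le\sqrt2\,\sigma$. Since $Y$ takes
each value with probability at most $1/b$, some $b/2$ or more points are pairwise
within distance $2\sqrt2\,\sigma\le s$. Now use transitivity.

{\em (2) If $y\in N(z)$ then $d(z,y)\le s$.} Generate $Y$ by choosing $Z$ from
$\mu(o,\cdot)$ and then a uniform point of $N(Z)$. The conditional variance of
$\varphi_Y$ given $Z=z$ is $\frac1{2D^2}\sum_{y,y'\in N(z)}d(y,y')^2$. By invariance it
does not depend on $z$, so it is at most $\sigma^2$. Thus $d(z,y)\le D\sigma$.

{\em (3) The closed ball $\mathcal B$ of radius $\sqrt{e_n}$ about $o$ has at most
$2/e_n$ points.} Its points satisfy $\langle\varphi_o,\varphi_y\rangle\ge e_n/2$, while
$\sum_y\langle\varphi_o,\varphi_y\rangle=1$.

The component of $o$ in the graph of $N$ is infinite, so some path from $o$ in this
graph leaves $\mathcal B$. By (2) its steps have $d$-length at most $s$. In particular
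$s>0$. Put $t=\sqrt{e_n}/s$, and suppose that $t\ge4$. For each integer $i\ge0$ with
$4i+2\le t$, the path contains a point $y_i$ with $4is\le d(o,y_i)\le(4i+1)s$. There
are at least $t/8$ such integers. The balls of radius $s$ about the $y_i$ are disjoint
and lie in $\mathcal B$. By (1) and (3), $tb/16\le2/e_n$, that is,
\[
t\le 32/(be_n).
\]
This also holds when $t<4$, because $be_n\le1$.

With $x_n=be_n$ and $c=(64D)^{-2}$, the last bound reads $x_{n+1}\le x_n(1-cx_n^2)$.
Thus $x_{n+1}^{-2}\ge x_n^{-2}+2c$, and since $x_1\le1$ we get $x_n^{-2}\ge cn$.
Finally, \eqref{mtp} gives $\sum_yP^n(y,z)^2=e_n$, so $P^{2n}(x,z)\le e_n$ by the
Cauchy--Schwarz inequality.
\end{proof}

\subsection{Transport and growth of Poisson sets}

Fix a finite-range kernel $w$ of mass $M$, and write $\sT=\sT_w$. Throughout, $M$ is
assumed large. Each of the finitely many conditions imposed on it involves only $D$.
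Put
\[
K=M^{1/3},\qquad \varepsilon=e^{-\sqrt M/5},\qquad j=2\lceil M^7\rceil .
\]

The values of $w$ may range over many orders of magnitude, so we cut $w$ into four
layers of equal mass. Choose $0<u_3<u_2<u_1$ such that
$\sum_z\min(w(o,z),u_i)=(4-i)M/4$, and set
\[
w_1=w-w\wedge u_1,\quad w_2=w\wedge u_1-w\wedge u_2,\quad
w_3=w\wedge u_2-w\wedge u_3,\quad w_4=w\wedge u_3 .
\]
Each $w_i$ is a non-decreasing function of $w$ and has mass $M/4$. Define
\[
\mu_i=4w_i/M,\qquad P_i=\mu_i\rho\quad(i\le4),\qquad\qquad b_i=M/u_i\quad(i\le3),
\]
so that $b_1\le b_2\le b_3$. For $i\le3$, $w_i$ is positive only where $w>u_i$, and
$w_{i+1}\le u_i$. Using \eqref{mtp} for the columns, we get
\begin{equation}\label{layers}
\text{each row and column of $w_i$ has at most $b_i$ non-zero entries,}
\qquad \mu_{i+1}\le4/b_i .
\end{equation}
Lemma~\ref{lem:spread} then gives, for $i\le3$,
\begin{equation}\label{spread}
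P_{i+1}^{\,j}(x,z)\le\frac{256D}{b_i\,M^{7/2}}\le\frac1{10M^3\,b_i}.
\end{equation}

\begin{lemma}\label{lem:transport}
Let $f=f_1+\dots+f_4$ be a sum of intensities. Suppose that $|f_4|\le K$, and that
$\|f_i\|_\infty\le K/b_i$ for $i\le3$. Then
\begin{equation}
\sT\Poi(f)\ \succeq\ \Poi\Big((1-\varepsilon)\sum_if_iP_i\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi_i$ be independent Poisson processes with intensities $f_i$, and let $\Pi$ be
their sum. Then $\max_{x\in\Pi}w(x,z)\ge\sum_i\max_{x\in\Pi_i}w_i(x,z)$. By
independence and \eqref{shift}, it suffices to show for each $i$ and $F$ that
\begin{equation}\label{onelayer}
\EE\exp\Big(-\sum_{z\in F}\max_{x\in\Pi_i}w_i(x,z)\Big)
\le\exp\big(-(1-\varepsilon)(f_i\mu_i)(F)\big).
\end{equation}
Let $n_z(u)$ be the number of points $x$ of $\Pi_i$ with $w_i(x,z)>u$. Put
$L=\lceil\sqrt M\rceil$ and
\[
\Phi(\Pi_i)=\frac1L\sum_{z\in F}\int_0^\infty\min(L,n_z(u))\,du
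\ \le\ \sum_{z\in F}\max_{x\in\Pi_i}w_i(x,z).
\]
The increments of $\Phi$ are non-negative and non-increasing, and satisfy
\[
\partial_x\Phi=\frac1L\sum_{z\in F}\int_0^{w_i(x,z)}1_{\{n_z(u)<L\}}\,du
\ \ge\ \frac M{4L}\sum_{z\in F}\mu_i(x,z)1_{\{n_z(0)<L\}} .
\]
The last sum lies in $[0,1]$, and $1-e^{-ct}\ge(1-e^{-c})t$ for $t\in[0,1]$. By the
hypothesis and \eqref{layers}, $n_z(0)$ is a Poisson variable of mean at most $K$. So
$\PP(n_z(0)\ge L)\le(eK/L)^L\le e^{-L}$. Therefore
\[
\EE\big[1-e^{-\partial_x\Phi}\big]\ge(1-e^{-M/(4L)})(1-e^{-L})\,\mu_i(x,F)
\ge(1-\varepsilon)\,\mu_i(x,F).
\]
Lemma~\ref{lem:tail} now gives \eqref{onelayer}.
\end{proof}

We measure the size of a finite set $Y$ through its offspring in the third layer. Let
\[
v=\frac KM\,w_3=\frac K4\,\mu_3,\qquad g_Y=\max_{y\in Y}v(y,\cdot),\qquad H(Y)=|g_Y| .
\]
Since $v\le w$ and $v\le K/b_2$, relation \eqref{shift} gives
\begin{equation}\label{restart}
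\sT Y\succeq\Poi(g_Y\rho),\qquad |g_Y\rho|=H(Y),\qquad
\|g_Y\rho\|_\infty\le K/b_2\le K/b_1 .
\end{equation}
Note also that $e^{-tH(Y)}=\PP(\sW_{tv}Y=\emptyset)$. By \eqref{mono},
$\xi\succeq\eta$ therefore implies $\EE e^{-tH(\xi)}\le\EE e^{-tH(\eta)}$ for $t>0$.

\begin{lemma}\label{lem:growth}
There is an integer $n_1=n_1(M)$ with the following property. If $\xi\succeq\Poi(f)$,
where $\|f\|_\infty\le K/b_1$ and $1\le|f|\le M^3$, then
\begin{equation}
\PP\big(H(\sT^{n_1}\xi)<M^3\big)\le Me^{-|f|/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $r=|f|$, $\ell=\lceil M^3\rceil$ and $n=\ell j$. Split $f$ into $\ell$ equal parts,
each of total mass at most $1$. The parts take turns in using the fourth layer. Part
$i$ is moved by $P_4$ during the steps $(i-1)j+1,\dots,ij$, and by $P_1$ during all
other steps.

Doubly stochastic kernels do not increase the supremum norm. So at each step the parts
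moved by $P_1$ have a sum bounded by $K/b_1$, while the part moved by $P_4$ has mass at
most $1$. We may thus apply Lemma~\ref{lem:transport} $n$ times, and obtain
\[
\sT^n\xi\succeq\Poi(f^*),\qquad
f^*=\frac{(1-\varepsilon)^n}{\ell}\sum_{i=1}^\ell
f\,P_1^{(i-1)j}P_4^{\,j}P_1^{(\ell-i)j}.
\]
Here $|f^*|\ge0.99\,r$, because $n$ is polynomial in $M$. By \eqref{spread},
$\|f^*\|_\infty\le1/(10b_3)$.

Apply Lemma~\ref{lem:tail} to $\Phi=4H/K$ and a Poisson process $\Pi$ of intensity
$f^*$. Its increments are non-negative and non-increasing, and
\[
\partial_x\Phi(\Pi)\ge\sum_z\mu_3(x,z)\,1_{\{g_\Pi(z)=0\}}\in[0,1].
\]
By \eqref{layers}, $\PP(g_\Pi(z)>0)\le b_3\|f^*\|_\infty\le1/10$. Hence
$\EE[1-e^{-\partial_x\Phi}]\ge0.9(1-e^{-1})>0.56$, and
$\EE\exp(-4H(\sT^n\xi)/K)\le e^{-r/2}$. Markov's inequality gives
\begin{equation}\label{double}
\PP\big(H(\sT^n\xi)<2r\big)\le e^{8r/K-r/2}\le e^{-r/3}.
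\end{equation}

Now condition on $Y=\sT^n\xi$, and suppose that $H(Y)\ge2r$. By \eqref{restart},
$\sT Y\succeq\Poi(f')$ for an intensity $f'\le K/b_1$ with $|f'|=\min(2r,M^3)$. So
\eqref{double} can be applied again. After $m=\lceil3\log_2M\rceil\le M$ successful
rounds we have $H\ge M^3$. Each round fails with conditional probability at most
$e^{-r/3}$. Take $n_1=m(n+1)-1$.
\end{proof}

\subsection{Doubling the mass}

The families mentioned in the outline are generated by the private offspring map
\[
\sB=\sB_{9MQ},\qquad\text{where }Q=P_2^{\,j}.
\]
Put $\beta=1/(18DM)$. We first show that a set $Y$ produces such families at the rate
$\beta g_Y$.

\begin{lemma}\label{lem:regroup}
For every finite $Y$ we have $\sT^{j+1}Y\succeq\sB\sN\sW_{\beta v}Y$.
\end{lemma}

\begin{proof}
Start from \eqref{restart}, and apply Lemma~\ref{lem:transport} $j$ times with the
second layer only. Since $(1-\varepsilon)^j\ge1/2$, this gives
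\[
\sT^{j+1}Y\succeq\Poi\big(\tfrac12\,g_Y\rho Q\big).
\]
On the other hand, the set $Z=\sN\sW_{\beta v}Y$ satisfies
$\PP(y\in Z)\le\beta D\,(g_Y\rho)(y)$. By Jensen's inequality,
\[
\PP(\sB Z\cap F=\emptyset)=\EE\exp\Big(-9M\sum_{y\in Z}Q(y,F)\Big)
\ge\exp\big(-\tfrac12\,(g_Y\rho Q)(F)\big).
\]
Thus $\Poi(\frac12g_Y\rho Q)\succeq\sB Z$.
\end{proof}

\begin{lemma}\label{lem:renorm}
Let $n_2=n_1+j+1$. There is a finite-range kernel $w'$ of mass $2M$ such that
\begin{equation}\label{renorm}
\sT^{n_2}\sB X\succeq\sB\,\sT_{w'}X\qquad\text{for all finite }X .
\end{equation}
There is also a random set $\zeta$ such that
\begin{equation}\label{launch}
\sT^{n_2+1}o\succeq\sB\zeta,\qquad
\PP(\zeta=\emptyset)\le Me^{-K/12}+e^{-\beta M^3}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the invariant percolation map $\sU=\sW_{\beta v}\sT^{n_1}\sB$. The set $\sB o$
is Poisson with an intensity of total mass $9M$, which by \eqref{spread} is bounded by
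$K/b_1$. Lemma~\ref{lem:growth} therefore gives
\[
\PP(\sU o=\emptyset)=\EE\,e^{-\beta H(\sT^{n_1}\sB o)}
\le Me^{-3M}+e^{-\beta M^3}<e^{-2M}.
\]
It follows that $\EE e^{-p|\sU o|}<e^{-2M}$ for large $p$. Lemma~\ref{lem:comp}
provides a finite-range kernel $w'$ of mass $2M$ with
$\sU X\succeq\sI_p\sU X\succeq\sW_{w'}X$. By Lemma~\ref{lem:regroup},
\[
\sT^{n_2}\sB X=\sT^{j+1}\sT^{n_1}\sB X\succeq\sB\sN\sU X\succeq\sB\sN\sW_{w'}X,
\]
which is \eqref{renorm}.

For \eqref{launch}, take $\zeta=\sN\sW_{\beta v}\sT^{n_1+1}o$. The domination is again
Lemma~\ref{lem:regroup}. By \eqref{restart}, Lemma~\ref{lem:growth} applies to
$\xi=\sT o$ with $|f|=H(\{o\})=K/4$, and this gives the probability bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:shared}}\label{sec:endshared}

Assume \eqref{mtp} first. Let $q_t(M)$ be the supremum of $\PP(\sT_w^to=\emptyset)$
over all finite-range kernels $w$ of mass $M$. By \eqref{iter}, \eqref{renorm} and
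\eqref{launch},
\[
\sT^{n_2t+n_2+1}o\succeq\sB\,\sT_{w'}^t\zeta .
\]
The empty set is absorbing, and $\sB$ maps a non-empty set to the empty set with
probability at most $e^{-9M}$. Hence, for all large $M$ and all $t\ge0$,
\[
q_{t+1}(M)\le q_t(2M)+\delta(M),\qquad
\delta(M)=Me^{-M^{1/3}/12}+e^{-M^2/(18D)}+e^{-9M}.
\]
Since $q_0=0$, it follows that
$q_t(M)\le\sum_{i\ge0}\delta(2^iM)\le\exp(-M^{1/4})$ for all $t$, provided that $M$
exceeds a number depending only on $D$.

It remains to reduce cases (a) and (b) to this one. The ratio
$\Delta(x,y)=|\Gamma_xy|/|\Gamma_yx|$ is an invariant positive rational number, and
$\Delta(x,y)\Delta(y,z)=\Delta(x,z)$; see \cite[Section~8.2]{LP}.

In case (a) the process stays in $V_0=\{y:\Delta(o,y)=1\}$. The subgroup of $\Gamma$
which preserves $V_0$ acts transitively on it. In the orbit of a pair $(x,y)\in V_0^2$,
each site of $V_0$ occurs $|\Gamma_xy|$ times as the first coordinate and $|\Gamma_yx|$
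times as the second. These numbers are equal, so \eqref{mtp} holds on $V_0$.

In case (b), choose $y_0\in N(o)$ with $\Delta(o,y_0)\ne1$, and a prime whose exponent
$d$ in $\Delta(o,y_0)$ is not zero. Let $\pi(y)\in\Z$ be the exponent of this prime in
$\Delta(o,y)$. The differences $\pi(y)-\pi(x)$ are invariant. Put
$\bar w(m)=\sum_{z:\pi(z)=m}w(o,z)$. The set $\pi(\sW_wX)$ is Poisson, and its
intensity at $m$ is
\[
\sum_{z:\pi(z)=m}\ \max_{x\in X}w(x,z)\ \ge\ \max_{i\in\pi(X)}\bar w(m-i).
\]
Moreover $\pi(N(Z))\supset\pi(Z)+\{0,d\}$. So, step by step, the projected process can
be coupled to contain the shared branching process on $\Z$ with kernel $\bar w(m-i)$
and neighborhoods $\{i,i+d\}$. This kernel has mass $M$, and \eqref{mtp} holds on $\Z$.
It suffices to take $M_0(D)$ at least as large as the threshold found above for $D=2$.
\qed

\section{Analysis: from the comparison to the critical behavior}\label{sec:analysis}

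Let $J$ be non-degenerate. Fix $\kappa>0$ so small that
\[
N(x)=\{x\}\cup\{y:J(x,y)\ge\kappa\}
\]
is a neighborhood system. If $J$ is positive on some unbalanced pair, take $\kappa$ so
small that $N$ contains such a pair too. For an integer $R\ge1$, let $S(x)=S_R(x)$ be
the set of sites reached from $x$ by a directed path of at most $R$ steps, each of which
has $J\ge1/R$. This is a finite set containing $x$.

\begin{lemma}\label{lem:seed}
There is $p>0$ such that $\sC_1Y\succeq\sS\sN\sI_pY$ for every finite $Y$.
\end{lemma}

\begin{proof}
Put $U(y)=S(N(y))$. Every site of $U(y)$ is reached from $y$ by a path of positive rates
inside $U(y)$. So with some probability $p_0>0$, the marks and arrows inside
$U(y)\times[0,1]$ connect $(y,0)$ to all of $U(y)\times\{1\}$. These events are
independent for disjoint sets $U(y)$. Since $\G$ is locally finite, each $U(y)$ meets
at most a fixed number $m$ of the sets $U(y')$, itself included.

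Given $F$, let $Y'=\{y\in Y:U(y)\cap F\ne\emptyset\}$. We can choose at least $|Y'|/m$
points of $Y'$ whose sets $U(y)$ are disjoint. With $p=p_0/m$,
\[
\PP(\sC_1Y\cap F=\emptyset)\le(1-p_0)^{|Y'|/m}\le e^{-p|Y'|}
=\PP(\sS\sN\sI_pY\cap F=\emptyset).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:criterion}
With $N,S,p$ as above, suppose that \eqref{crit} holds for some $T$ and some
$M\ge M_0(D)$. Then for every $t\ge0$,
\begin{equation}\label{lower}
\theta(J)\ \ge\ \big(1-e^{-M^{1/4}}\big)\big(1-\EE\,e^{-p|A_t|}\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $w$ be the kernel of Proposition~\ref{prop:comp}. If $J$ is positive only on
balanced pairs, then so is $w$, and case (a) of Theorem~\ref{thm:shared} holds.
Otherwise case (b) holds, by the choice of $\kappa$. Lemma~\ref{lem:seed} and
\eqref{comp} give
\[
\sC_{T+1}\sS X\succeq\sS\sN\sI_p\sC_T\sS X\succeq\sS\,\sT_wX .
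\]
By Lemma~\ref{lem:seed} and \eqref{iter}, for every $n$,
\[
A_{t+1+n(T+1)}\succeq\sS\,\sT_w^n\,\sN\sI_pA_t .
\]
By Theorem~\ref{thm:shared}, the probability that the right side is non-empty is at
least the right side of \eqref{lower}. Let $n\to\infty$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:cont}}]
We treat the convergence of $\theta$ in (i) and (ii) together. In (ii), $J$ is $\lambda$
times the adjacency matrix of $\G$. Let $\theta_n$ be the survival probability of the
$n$-th process, and $\theta$ that of the limit.

By Lemma~\ref{lem:finite}(iii), each $\PP(A_t\ne\emptyset)$ converges. The survival
probability is the infimum of these quantities over $t$, so
$\limsup\theta_n\le\theta$. For the opposite bound we may assume that $\theta>0$. In
(i) we may also assume that $J_n\le J$, since replacing $J_n$ by $\min(J_n,J)$ can only
decrease $\theta_n$.

Choose the parameters for the limiting process in the following order.
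\begin{enumerate}
\item Fix $N$ as above, and any $M\ge M_0(D)$. In (ii), take for $N(x)$ the ball of
radius $1$.
\item By Lemma~\ref{lem:finite}(ii), choose $R$ such that the process started from
$S(o)=S_R(o)$ dies out with probability less than $e^{-M}$. In (ii), take
$R\ge1/\lambda$, so that $S(x)$ is the ball of radius $R$.
\item For the $n$-th process use the same families $N$ and $S$, which in (ii) means
balls of the same radii in $\G_n$. The constant $p_0$ in Lemma~\ref{lem:seed} depends
continuously on finitely many rates, and $m$ depends only on a ball of fixed radius.
Choose one $p>0$ for which that lemma holds for the limit and for all large $n$.
\item By Lemma~\ref{lem:finite}(i), choose $T$ such that \eqref{crit} holds.
\end{enumerate}

By Lemma~\ref{lem:finite}(iii), the strict inequality \eqref{crit} holds for the $n$-th
process when $n$ is large. One of the cases (a), (b) of Theorem~\ref{thm:shared} also
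applies to it. In (i) this is because $J_n\le J$. In (ii), use the full automorphism
group of $\G_n$: either some edge is unbalanced, or all pairs are balanced. The value
of $D$ is the same for all large $n$.

The proof of Proposition~\ref{prop:criterion} therefore applies to the $n$-th process.
Letting $n\to\infty$ in \eqref{lower}, we obtain
\[
\liminf_n\theta_n\ge\big(1-e^{-M^{1/4}}\big)\big(1-\EE\,e^{-p|A_t|}\big),
\]
where $A_t$ is the limiting process. As $t\to\infty$ the last factor tends to $\theta$,
by Lemma~\ref{lem:finite}(i). Since $M$ was arbitrary, $\liminf\theta_n\ge\theta$.

It remains to treat the critical points in (ii). If $\lambda>\lambda_c(\G)$, then
$\theta_{\G_n}(\lambda)\to\theta_\G(\lambda)>0$. Hence
$\limsup\lambda_c(\G_n)\le\lambda_c(\G)$. If $\lambda<\lambda_c(\G)$, then \eqref{AJ}
provides $t$ with $\EE|A_t|<1$ on $\G$. By Lemma~\ref{lem:finite}(iii) the same holds on
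$\G_n$ for large $n$. Additivity gives $\EE|A_{mt}|\le(\EE|A_t|)^m\to0$, so the process
on $\G_n$ dies out. Hence $\liminf\lambda_c(\G_n)\ge\lambda_c(\G)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
For $\lambda>0$ the kernel $\lambda J$ is non-degenerate, so $\theta(\lambda J)$ is
continuous at $\lambda$ by Theorem~\ref{thm:cont}(i). It vanishes on the non-empty
interval $[0,\lambda_c)$, and therefore also at $\lambda_c$.
\end{proof}

\section{Remarks}\label{sec:remarks}

\noindent{\em 1.} Non-degeneracy is exactly the condition under which survival is
stable. If $J$ is degenerate, then each of its finite-range truncations confines the
infection to a finite set. So the conclusion of Theorem~\ref{thm:cont}(i) fails whenever
$\theta(J)>0$. Such kernels exist. Athreya and Swart~\cite{AS} give surviving contact
processes on the hierarchical group $\bigoplus\Z/2\Z$. This is a subgroup of the
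lamplighter group, and their kernels extend by invariance to its Cayley graphs. We do
not decide here whether a degenerate kernel can survive at its critical point.

\medskip\noindent{\em 2.} The proof gives no modulus of continuity for $\theta$, because
$R$ and $T$ are obtained from limit statements. In particular it does not provide an
upper bound to accompany the linear lower bound on $\theta$ near $\lambda_c$ which was
proved in~\cite{AJ}.

\medskip\noindent{\em 3.} On some graphs there is a second threshold, for the return of
the infection to its starting point. The comparison does not keep track of where the
population goes, and we make no claim about that transition.

\appendix

\section{Passage to continuous time}\label{app:disc}

We prove \eqref{marg} for $\sU=\sC_T\sS$. Divide $[0,T]$ into $n$ equal intervals, and
form a directed graph on $V\times\{0,\dots,n\}$ as follows. The edge from $(y,i-1)$ to
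$(y,i)$ is open if $y$ has no healing mark in the $i$-th interval. For $y'\ne y$, the
edge from $(y,i-1)$ to $(y',i)$ is open if that interval contains an arrow from $y$ to
$y'$. The edges are independent. They define a percolation map $\sC^{(n)}$, and
\eqref{marg} holds for $\sC^{(n)}\sS$.

Let $U$ be the set reached from $S(X)$ by time $T$ when healing marks are ignored. It is
almost surely finite, by comparison with a Yule process. Up to time $T$ the sites of $U$
carry finitely many healing marks and outgoing arrows, which occur at distinct times.
For large $n$ each interval contains at most one of these. The discrete and continuous
processes started from any subset of $S(X)$ then agree at all the grid times. Thus,
almost surely, $\sC^{(n)}\sS X=\sU X$ and $\sC^{(n)}\sS x=\sU x$ for all large $n$. Now
\eqref{marg} follows by bounded convergence.

\section{Standard facts about finite infections}

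Let $q(X)$ be the probability that the contact process started from the finite set $X$
dies out.

\begin{lemma}\label{lem:finite}
{\rm(i)} For $p>0$, $\EE e^{-p|A_t^X|}\to q(X)$ as $t\to\infty$.

{\rm(ii)} If $\theta(J)>0$, then $q(S_R(o))\to0$ as $R\to\infty$.

{\rm(iii)} In either setting of Theorem~\ref{thm:cont}, fix $t$ and a finite initial set
$X$, transferred to $\G_n$ in setting {\rm(ii)} by isomorphisms of large balls. Then the
law and the mean of $|A_t^X|$ for the $n$-th process converge to those for the limit.
\end{lemma}

\begin{proof}
By L\'evy's zero-one law, $q(A_t^X)\to0$ almost surely on the event of survival. For any
$Y$ we have $q(Y)\ge(1+|J|)^{-|Y|}$, since each site of $Y$ may heal before its first
outgoing arrow. So $|A_t^X|\to\infty$ on survival, which gives (i).

If $\theta(J)>0$, it also follows that $A_t$ takes, with positive probability, values
$Y$ for which $q(Y)$ is as small as we wish. Each such $Y$ is a finite set of sites
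which can be reached from $o$ by steps of positive rate. It is therefore contained in
$S_R(o)$ for large $R$. This gives (ii).

For (iii), the numbers of sites reached by time $t$ in all the processes are dominated
by one Yule process, so they are uniformly integrable. Couple the $n$-th process with
the limit through their common rates. In setting (i), the probability that they differ
by time $t$ is at most $|X|\,t\,e^{|J|t}\sum_y|J_n(o,y)-J(o,y)|$. In setting (ii) the
analogous bound, with $\lambda_n-\lambda$, applies until the infection reaches the
boundary of a ball on which the two graphs agree. The radius of this ball can be taken
to infinity with $n$. By the Yule bound, the probability of reaching its boundary by
time $t$ tends to zero.
\end{proof}

\end{document}
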